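\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}^3}

\title{Ranks of finite quotients of\\ hyperbolic 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rank of a closed hyperbolic 3-manifold group is not bounded by any linear function of the largest rank of its finite quotients. For each $k\ge 2$ we give such a group which needs more than $k^6/4$ generators, while each of its finite quotients is generated by $4k^5$ elements.
\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group and $\rk(G)$ the least number of elements generating it. The least number $\rk(\widehat G)$ of topological generators of its profinite completion equals the largest rank of a finite quotient of $G$. Thus $\rk(\widehat G)\le \rk(G)$.

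For polycyclic groups, P. Linnell and D. Warhurst \cite{LiW} proved that this inequality is almost an equality:

\begin{thm}\label{polycyclic}
If $G$ is polycyclic, then $\rk(G)\le \rk(\widehat G)+1$.
\end{thm}

Nothing of this kind holds for all residually finite groups, by work of G. Noskov \cite{No} and D. Wise \cite{Wi}:

\begin{thm}\label{wise}
There are finitely generated residually finite groups $G$ of arbitrarily large rank with $\rk(\widehat G)\le 3$.
\end{thm}

Hyperbolic 3-manifold groups have so many finite quotients that no finitely generated proper subgroup is dense in $\widehat G$. This leads to the question whether $\rk(G)=\rk(\widehat G)$ for these groups (see the questions closing Agol's address \cite{Ag2}), and to the weaker question whether the two ranks at least agree up to a universal factor. We answer the weaker question, and hence both, in the negative. Throughout, a {\it hyperbolic 3-manifold} is a compact orientable 3-manifold whose interior has a complete hyperbolic metric of finite volume.

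\begin{thm}\label{main}
For each integer $k\ge2$ there is a closed hyperbolic 3-manifold whose fundamental group $G$ satisfies
$$\rk(G)>\frac{k^6}{4}\qquad\text{and}\qquad \rk(\widehat G)\le 4k^5 .$$
So the ratio $\rk(G)/\rk(\widehat G)$ is unbounded, and no inequality $\rk(G)\le C\rk(\widehat G)^a$ with $a<6/5$ holds for all closed hyperbolic 3-manifold groups.
\end{thm}

The manifolds are Dehn fillings. Let $X$ be a hyperbolic 3-manifold with cusps. A {\it multislope} $\mu$ is a choice of slope $\mu(T)$ on each torus $T\subset\partial X$, and $X(\mu)$ is the closed manifold obtained by filling along it. Call a sequence of multislopes $\mu_j$ {\it generic} if the intersection number $|\mu_j(T)\cdot z|$ tends to infinity for each $T$ and each nonzero $z\in H_1(T;\Z)$. The lengths of the slopes then tend to infinity, so $X(\mu_j)$ is hyperbolic for large $j$ \cite{Th}. Theorem \ref{main} is therefore obtained by combining the next two theorems.

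\begin{thm}\label{examples}
For each $k\ge2$ there are a hyperbolic 3-manifold $X$ with more than $k^6$ cusps and a generic sequence $\mu_j$ such that every finite quotient of every $\pi_1(X(\mu_j))$ is generated by $4k^5$ elements.
\end{thm}

\begin{thm}\label{lower}
If $X$ is a hyperbolic 3-manifold with $N\ge1$ cusps and $\mu_j$ is a generic sequence, then $\rk(\pi_1(X(\mu_j)))>N/4$ for all large $j$.
\end{thm}

Our argument has parallels with the two ways in which J. Lin and S. Wang \cite{LW} control ranks in their study of fixed subgroups. For an upper bound, they view a double as a Dehn filling on curves lying in a surface, and pay one generator for each curve \cite[Lemma 2.1]{LW}. For a lower bound, they apply ``half lives, half dies'' to the boundary components of a finite cover \cite[Lemmas 4.2 and 4.3]{LW}.

In Theorem \ref{examples} a count resembling the first is made in $k$ ways at once. The manifold $X$ is a finite cover of the Borromean rings complement. It is also the complement of $k^6$ curves in a manifold with $k$ different fibrations. Each curve lies in a fiber of each fibration, and so receives $k$ different framings. In the $s$-th count, the generator paid for a curve is an $n_s$-th root of an element which has already been generated, and we make $n_1,\dots,n_k$ pairwise coprime. We show that in a finite quotient such a root costs, on average over $s$, at most $1/k$ of a generator. The use of coprimality to save generators in finite quotients goes back to Kov\'acs and Sim \cite{KS}, for free products.

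The Heegaard genus of generic fillings was studied by Moriah and Rubinstein \cite{MR}. For the rank we need a different argument, which must not be visible in finite quotients of the filled manifold. We trade a generating set of $\pi_1(X(\mu_j))$ for a large subgroup of $\pi_1(X)$ with small first Betti number $b_1$, to which the second count of Lin and Wang applies.

\begin{thm}\label{trade}
Let $X$ be a hyperbolic 3-manifold with cusps and $\mu_j$ a generic sequence. If $\rk(\pi_1(X(\mu_j)))\le r$ for infinitely many $j$, then $\pi_1(X)$ has a finitely generated subgroup $K$ with $b_1(K)\le 4r-2$ which either has finite index or is geometrically infinite.
\end{thm}

The proof rests on the Nielsen theory of Kapovich and Weidmann \cite{KW1}. Its inductive scheme follows \cite{KW2} and \cite{So}.

Section 2 contains the construction, the proof of Theorem \ref{examples}, and a version of Theorem \ref{main} with a cusp. Section 3 proves Theorem \ref{trade}, and Section 4 deduces Theorem \ref{lower}.

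We write $b_1(K)=\dim \mathrm{Hom}(K,\Q)$, and we do not distinguish the complement of a link from its exterior. Standard facts on 3-manifolds can be found in \cite{He} and \cite{Th}, and those on geometrically finite groups in \cite{Bo}.

\section{Proof of Theorem \ref{examples}}

Fix $k\ge2$, and use coordinates $(x,y,t)$ on the 3-torus $\R/\Z\times\R/\Z\times\R/4k\Z$. For each $i\in\Z/4k\Z$ remove the open solid torus
$$\{|t-i|<\tfrac14,\ y\notin[-\tfrac14,\tfrac14]\}\ \ (i\text{ odd}),\qquad
\{|t-i|<\tfrac14,\ x\notin[-\tfrac14,\tfrac14]\}\ \ (i\text{ even}).$$
Call the result $W$. The slab $W_i=W\cap\{|t-i|\le\frac12\}$ is the product of a pair of pants and a circle $h_i$. This circle is parallel to the $x$-axis for odd $i$ and to the $y$-axis for even $i$.

Let $c\subset W$ be the circle $x=y=0$, with meridian $m$ and with the longitude $\lambda$ given by the product structure. The quotient of $W-c$ by $t\mapsto t+2$ is a 3-torus with three disjoint circles removed, one parallel to each axis. This is the well-known description of the complement of the Borromean rings, which is hyperbolic \cite{Th}. So $W-c$ is hyperbolic.

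To an integer vector $f=(f_i)_{i\in\Z/4k\Z}$ we attach a loop $(\alpha,\beta):\R/4k\Z\to\R^2$. On $[i+\frac14,i+\frac34]$ it is constant, equal to $(f_i,f_{i+1})$ for odd $i$ and to $(f_{i+1},f_i)$ for even $i$. On each remaining interval it runs along the segment joining the two neighbouring values, with a smooth parametrization independent of $f$. Put
$$\Phi_f(x,y,t)=\alpha(t)x+\beta(t)y\ \in\R/\Z .$$
This is well defined on $W$. Indeed $\beta(t)$ is an integer unless $t$ is within $\frac14$ of an odd integer, in which case $y$ is read as a real number in $[-\frac14,\frac14]$. The same holds for $\alpha$ and $x$ near even integers. The map $\Phi_f$ depends linearly on $f$, vanishes on $c$, and has degree $f_i$ on $h_i$.

\begin{lem}\label{fibration}
If no $f_i$ is zero, then $\Phi_f$ is a fibration whose fiber has Euler characteristic $-\sum|f_i|$. The curve $c$ lies in a fiber, and its framing by this fiber is $\lambda+sm$, where $s$ is the winding number of $(\alpha,\beta)$ about the origin.
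\end{lem}

\begin{proof}
On each circle of the product $W_i$, the map $\Phi_f$ is a covering of degree $f_i$. So $\Phi_f$ is a fibration, and a fiber meets $W_i$ in an $|f_i|$-fold cover of a pair of pants. Near $c$, the fiber over $0$ is given by $\alpha(t)x+\beta(t)y=0$. So the framing is the normal field $(-\beta,\alpha,0)$, which turns $s$ times relative to the product framing. We orient $m$ in the positive sense of the $(x,y)$-plane.
\end{proof}

For $s=0,1,\dots,k$ define the vector $f^s$ by
$$(f_{4i-3},f_{4i-2},f_{4i-1},f_{4i})=(-1,\ e_i,\ 1,\ 1),\qquad e_i=2(i-s)-1,\qquad i=1,\dots,k .$$
The $i$-th block contributes the rectangle
$$(-1,1)\to(-1,e_i)\to(1,e_i)\to(1,1)\to(-1,1)$$
to the loop $(\alpha,\beta)$. It winds once about the origin if $e_i<0$, that is if $i\le s$, and not at all otherwise. So the winding number for $f^s$ is $s$. Moreover
$$\sum_i|f^s_i|=3k+s^2+(k-s)^2\le k^2+3k. \eqno(2.1)$$

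Let $\varphi_s:\pi_1(W)\to\Z$ be induced by $\Phi_{f^s}$. Let $\psi$ be induced by the vector with blocks $(0,1,0,0)$. Then $\varphi_s=\varphi_0-2s\psi$. The homomorphism $\theta=(\varphi_0,\psi):\pi_1(W)\to\Z^2$ kills $c$. It is onto, because $\theta(h_3)=(1,0)$ and $\theta(h_2)=(1,1)$.

Let $W'\to W$ be the cover corresponding to $\theta^{-1}(k^3\Z^2)$. It has degree $n=k^6$, and the preimage of $c$ consists of $n$ curves $c_1,\dots,c_n$, each mapped homeomorphically to $c$. We define
$$X=W'-(c_1\cup\dots\cup c_n).$$
This is a finite cover of $W-c$, so it is hyperbolic. It has more than $k^6$ cusps, since $\partial W'\neq\emptyset$. We keep the names $m,\lambda$ for the lifted curves on the torus around each $c_l$. Put $w=k^5+3k^4+2$.

\begin{lem}\label{sweep}
Let $1\le s\le k$. The group $\pi_1(X)$ is generated by $w$ elements $a_1,\dots,a_w$ together with peripheral subgroups $P_1,\dots,P_n$, one for each of the curves $c_l$ in a suitable order, such that for each $l$ the element $\lambda+sm$ of $P_l$ lies in
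$\langle a_1,\dots,a_w,P_1,\dots,P_{l-1}\rangle$.
\end{lem}

\begin{proof}
We have $\varphi_s(\pi_1(W'))=k^3\Z$. So $\Phi_{f^s}$ lifts to a fibration of $W'$ with connected fiber $F$, and $F$ covers the fiber of $\Phi_{f^s}$ with degree $k^3$. By Lemma \ref{fibration} and (2.1), $\pi_1(F)$ is free of rank at most $1+k^3(k^2+3k)=w-1$.

Each $c_l$ lies in a fiber, with framing $\lambda+sm$. After a small isotopy the curves lie in distinct fibers, all different from $F$, and their framings are unchanged. Cut $X$ along $F$. We get $F\times[0,1]$ minus $n$ curves at distinct levels, which we number from bottom to top.

If $d\subset F$ is a simple closed curve, then $F\times[0,1]-d\times\{\frac12\}$ deformation retracts to the union of $F\times\{0\}$, the torus around the curve, and the vertical annulus joining them. So its group is generated by that of $F\times\{0\}$ and that of the torus, and the framing curve on the torus lies in the former. Apply this to the $n$ levels in turn. For $a_1,\dots,a_w$ take generators of $\pi_1(F)$ and one stable letter for regluing $F$, adding trivial elements if necessary.
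\end{proof}

Now let $q$ be a positive multiple of $k!$. Fill the torus around each $c_l$ along the slope
$$(q^2+1)m+q\lambda ,$$
and fill the other tori by the same formula in any fixed bases. As $q\to\infty$ these multislopes form a generic sequence. Indeed, the intersection number with $am+b\lambda$ is $\pm(b(q^2+1)-aq)$.

Let $G$ be the group of the filled manifold. Let $\gamma_l\in G$ represent the core of the solid torus replacing $c_l$. The corresponding peripheral subgroup maps onto a conjugate of $\langle\gamma_l\rangle$, and $\lambda+sm$ maps to the $n_s$-th power of a generator, where
$$n_s=q^2+1-sq .$$
The numbers $n_1,\dots,n_k$ are pairwise coprime. For a prime dividing $n_s$ and $n_{s'}$, with $s\ne s'$, divides $(s-s')q$. It then divides $q$, whereas $n_s\equiv1\pmod q$.

The next lemma is the point at which the $k$ counts are averaged. We use the Shannon entropy $\mathsf H$ of random variables with finitely many values.

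\begin{lem}\label{count}
Let $A$ be a normal subgroup of a finite group $E$. Any homomorphism $G\to E/A$ has at most $|A|^{w+n/k}$ lifts to $E$.
\end{lem}

\begin{proof}
Assume the set $\Omega$ of lifts is not empty, and choose $\rho\in\Omega$ uniformly at random. For $g\in G$, the random element $\rho(g)$ lies in a fixed coset of $A$, so $\mathsf H(\rho(g))\le\log|A|$. Put
$$\mathsf h_s(g)=\mathsf H\bigl(\rho(g)\mid\rho(g)^{n_s}\bigr).$$

First, $\mathsf h_s(g)$ depends only on the conjugacy class of $g$. To see this, let $u\in G$ and fix $e\in E$ in the coset which contains $\rho(u)$. The random elements $\rho(ugu^{-1})$ and $e\rho(g)e^{-1}$ always lie in the same $A$-conjugacy class. Both have distributions invariant under conjugation by $A$, because $\Omega$ is invariant. So they have the same distribution, and $\mathsf h_s(ugu^{-1})=\mathsf h_s(g)$.

Second, we claim that
$$\sum_{s=1}^k\mathsf h_s(g)\le\log|A|. \eqno(2.2)$$
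Write $\xi=\rho(g)$ as $\xi_0\xi_1\cdots\xi_k$. Here $\xi_s$, for $s\ge1$, is the component of $\xi$ in $\langle\xi\rangle$ at the primes dividing $n_s$, and $\xi_0$ is the component at the remaining primes. For $s'\ne s$, the element $\xi_{s'}$ is a function of $\xi^{n_s}$. Hence
$$\mathsf h_s(g)=\mathsf H(\xi_s\mid\xi^{n_s})\le \mathsf H(\xi_s\mid\xi_1,\dots,\xi_{s-1}).$$
By the chain rule, the right sides add up to $\mathsf H(\xi_1,\dots,\xi_k)\le\mathsf H(\xi)$. This gives (2.2).

Now fix $s$. By Lemma \ref{sweep}, $G$ is generated by $w$ elements followed by conjugates of the $\gamma_l$ in some order, and the $n_s$-th power of each of these conjugates is a word in the generators before it. Since $\rho$ is determined by its values on the generators, the chain rule gives
$$\log|\Omega|=\mathsf H(\rho)\le w\log|A|+\sum_{l=1}^n\mathsf h_s(\gamma_l).$$
Average over $s=1,\dots,k$ and apply (2.2) to each $\gamma_l$.
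\end{proof}

To pass from lifts to generators we use a result from the theory of crowns, which depends on the classification of finite simple groups. Let $A$ be a nonabelian minimal normal subgroup of a finite group $Q$. Put $E=Q/C_Q(A)$ and regard $A$ as a subgroup of $E$. The crown of $A$ provides an integer $\delta=\delta_Q(A)\ge 1$ and an epimorphism from $Q$ onto
$$E_\delta=\{(e_1,\dots,e_\delta)\in E^\delta : e_1A=\dots=e_\delta A\}.$$

\begin{thm}[{\cite[Lemma 12 of the arXiv version]{LT}}]\label{crown}
In this situation, suppose that $Q/A$ is generated by $d\ge2$ elements and that $\delta\le|A|^{d-8/5}$. Then $Q$ is generated by $d$ elements.
\end{thm}

\begin{lem}\label{generate}
Every finite quotient of $G$ is generated by $d=w+n/k+2$ elements.
\end{lem}

\begin{proof}
Let $Q$ be a smallest finite quotient for which this fails, and let $A$ be a minimal normal subgroup of $Q$. Choose $g_1,\dots,g_d$ generating $Q$ modulo $A$.

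Suppose $A$ is abelian. For any $u_1,\dots,u_d\in A$, the subgroup $\langle g_1u_1,\dots,g_du_d\rangle$ is proper and maps onto $Q/A$. Its intersection with $A$ is normal in $Q$, hence trivial, so it is a complement to $A$. Different tuples $(u_i)$ give different complements. Thus $Q\to Q/A$ has at least $|A|^d$ sections, and the epimorphism $G\to Q/A$ has at least $|A|^d$ lifts. This contradicts Lemma \ref{count}.

Suppose $A$ is nonabelian. The $\delta$ coordinates of the epimorphism $G\to Q\to E_\delta$ are distinct lifts of one homomorphism $G\to E/A$. So $\delta\le|A|^{d-2}$ by Lemma \ref{count}. Now Theorem \ref{crown} contradicts the choice of $Q$.
\end{proof}

Since $d=2k^5+3k^4+4\le4k^5$ for $k\ge2$, Theorem \ref{examples} is proved. \qed

\medskip
Granting Theorem \ref{lower}, the same construction gives examples which are not closed.

\begin{pro}\label{cusped}
For each $k\ge2$ there is a hyperbolic 3-manifold with one cusp whose group $G$ satisfies $\rk(G)>k^6/4$ and $\rk(\widehat G)\le4k^5$.
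\end{pro}

\begin{proof}
Leave one torus of $\partial W'$ unfilled. The result is hyperbolic for large $q$. Lemmas \ref{count} and \ref{generate} use only the fillings around the $c_l$, so the upper bound is unchanged. The group maps onto that of the closed filling, so the lower bound follows from Theorem \ref{lower}.
\end{proof}

\begin{rmk}
Lemma \ref{sweep} also gives $\rk(G)\le k^6+w$, so the rank of these groups has order exactly $k^6$. We do not claim that the exponent $6/5$ is best possible. We do not know whether the rank of a hyperbolic 3-manifold group is bounded by some function of $\rk(\widehat G)$.
\end{rmk}

\section{Proof of Theorem \ref{trade}}

Write the interior of $X$ as $\HH/\Gamma$. Put $M_j=X(\mu_j)$ and $G_j=\pi_1(M_j)$, and let $\rho_j:\Gamma\to G_j$ be the quotient map. The letter $P$ will denote a maximal parabolic subgroup of $\Gamma$, so $P\cong\Z^2$.

If a subgroup $K\le\Gamma$ contains a finite index subgroup of $P$, its image may contain all of $\rho_j(P)$. We first enlarge $K$ to allow for this. Call $K$ {\it saturated} if $P\le K$ whenever $K\cap P$ has rank two.

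\begin{lem}\label{saturate}
Each finitely generated $K\le\Gamma$ lies in a finitely generated saturated subgroup $K^*$ with $b_1(K^*)\le b_1(K)$.
\end{lem}

\begin{proof}
Adjoin to $K$ every $P$ which meets it in rank two, repeat this indefinitely, and let $K^*$ be the union. It is the smallest saturated subgroup containing $K$. A homomorphism $K^*\to\Q$ which vanishes on $K$ vanishes at every stage, so $b_1(K^*)\le b_1(K)$. It remains to prove that $K^*$ is finitely generated.

We claim that each finitely generated, noncyclic, freely indecomposable $H\le K^*$ lies in a saturated subgroup $H'\le K^*$ with the same three properties. We argue as Scott does in \cite{Sc}. Let $V=\HH/K^*$. The group $H$ is finitely presented \cite{Sc}. So up to conjugacy, the inclusion $H\to\pi_1(V)$ factors through $\pi_1(Z)$ for some compact connected submanifold $Z\subset V$. Choose $Z$ to minimize the sum of the squares of the genera of its boundary components. Fill in the boundary spheres by balls, which is possible since $V$ is irreducible and $H\ne1$.

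Then $\partial Z$ is incompressible in $V$. Indeed, a compression on the outside adds a 2-handle and keeps the factorization. A compression on the inside splits $\pi_1(Z)$ as a free product, and by Kurosh's theorem $H$ is conjugate into the group of one of the resulting pieces. Either would contradict minimality. Hence $\pi_1(Z)$ injects into $K^*$ and is freely indecomposable. Let $H'$ be a conjugate of it which contains $H$.

To see that $H'$ is saturated, let $H'\cap P$ have rank two. Then $P\le K^*$. Consider the tree dual to the preimage of $\partial Z$ in $\HH$, and let $v$ be the vertex with stabilizer $H'$. A finite index subgroup of $P$ fixes $v$, so $P$ fixes some vertex. If that vertex is not $v$, then $H'\cap P$ fixes an edge at $v$. The stabilizer of this edge is a closed surface group containing $\Z^2$, so it is the group of a torus in $\partial Z$, and it lies in $P$. This torus lifts to an embedded incompressible torus in $\HH/P\cong T^2\times\R$, so its group is all of $P$. In either case $P$ fixes $v$, and the claim is proved.

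The {\it Scott complexity} of a finitely generated group with Grushko decomposition $H_1*\dots*H_a*F_b$ is the pair $(a+b,b)$, ordered lexicographically. Here $F_b$ is free of rank $b$, and the $H_i$ are freely indecomposable and not infinite cyclic. An epimorphism which is injective on each $H_i$ either is an isomorphism or lowers the complexity (\cite{Sc}; see also \cite{Sw}).

Among the finitely generated groups between $K$ and $K^*$, choose one of least complexity, say $H_1*\dots*H_a*F_b$. Let $K'=\langle H_1',\dots,H_a',F_b\rangle$. By minimality, the epimorphism $H_1'*\dots*H_a'*F_b\to K'$ is an isomorphism. So each $\Z^2$ in $K'$ is conjugate in $K'$ into some $H_i'$. Therefore $K'$ is saturated, and $K'=K^*$.
\end{proof}

We next choose metrics on the $M_j$. Fix a $\Gamma$-invariant family $\mathcal B$ of disjoint closed horoballs, one at each parabolic point, and a base point $o\in\HH$ outside them. Let $X_0$ be the compact manifold left after removing their interiors from $\HH/\Gamma$. We use the following form of the $2\pi$ theorem of Gromov and Thurston, which is a case of \cite[Theorem 2.1]{FKP}.

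\begin{thm}\label{twopi}
Suppose disjoint cusp neighbourhoods are bounded by horospherical tori on which the filling slopes have length $4\pi$. Then the hyperbolic metric outside these neighbourhoods extends over the filling solid tori to a Riemannian metric of sectional curvature at most $-1/2$.
\end{thm}

Give $M_j$ this metric for large $j$. The tori in Theorem \ref{twopi} move out the cusps as $j\to\infty$. So on any given compact subset of $\HH/\Gamma$, the metric is unchanged for large $j$. The universal cover $Y_j$ of $M_j$ is $\delta$-hyperbolic, with $\delta>0$ independent of $j$. We also write $o$ for its base point.

The closures of the components of the preimage of $M_j-X_0$ in $Y_j$ are called {\it tubes}. The horoball of $P$ corresponds to a tube $T_j(P)$ with stabilizer $\rho_j(P)$. The {\it depth} of a point of $Y_j$ is its distance from the preimage of $X_0$. The following facts hold for large $j$.

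\begin{itemize}
\item[(a)] Given $R$, there is a finite set $S\subset\Gamma$, independent of $j$, such that each $g\in G_j$ with $d(o,go)\le R$ lies in $\rho_j(S)$. There is also $\eta>0$, independent of $j$, such that no nontrivial element of $G_j$ moves a point of depth at most $R$ by less than $\eta$. A given nontrivial element of $\Gamma$ has nontrivial image in $G_j$.
\item[(b)] A point of depth at most $R$ is within $R+R_0$ of $G_jo$. If it lies in $T_j(P)$, it is within $R+R_P$ of $\rho_j(P)o$. The constants $R_0$ and $R_P$ are independent of $j$.
\end{itemize}

Fact (a) holds because the geodesic loops concerned lie where the metric is unchanged, and geodesic loops in $M_j$ are essential. Fact (b) holds because $X_0$ and its boundary tori are compact.

Call $K\le\Gamma$ {\it admissible} if it is nontrivial, finitely generated, saturated, geometrically finite and of infinite index. Genericity is used in the next lemma. This lemma is a Riemannian counterpart of the results of Groves and Manning on wide fillings \cite{GM}, and the gluing in its proof is in the spirit of \cite{BC}.

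\begin{lem}\label{convex}
Let $K$ be admissible. There are a constant $R$ and a finite set $\mathcal P(K)$ of maximal parabolic subgroups, each meeting $K$ nontrivially, with the following property. For large $j$ there is a nonempty closed convex $\rho_j(K)$-invariant set $C_j\ne Y_j$ which is the union of the tubes
$$\rho_j(g)T_j(P),\qquad g\in K,\quad P\in\mathcal P(K),$$
and of a set of points within distance $R$ of $\rho_j(K)o$. In particular $\rho_j(K)\ne G_j$.
\end{lem}

\begin{proof}
Let $\mathcal B_K\subset\mathcal B$ consist of the horoballs whose stabilizers meet $K$ nontrivially. By geometric finiteness they form finitely many $K$-orbits, and the set $U=Ko\cup\bigcup\mathcal B_K$ is quasiconvex. Let $\mathcal P(K)$ consist of the stabilizers of orbit representatives. Let $C$ be the closed convex hull of $U$. It lies in the $R_1$-neighbourhood of $U$ for some $R_1$. Let $D$ be the closure of $C-\bigcup\mathcal B_K$.

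We claim that $D/K$ is compact. It suffices to show, for $B\in\mathcal B_K$ with stabilizer $P$, that the part of $D$ within $R_1$ of $B$ is compact modulo $K\cap P$. This is clear if $K\cap P$ has rank two. Otherwise use the upper half-space model, with $B$ the set of points of height at least $1$. The centre of $B$ is a bounded parabolic point of $K$, so $U-B$ lies over a $(K\cap P)$-invariant strip of finite width. The open Euclidean half-balls of radius $1$ centred far from this strip miss $U$, and hence miss $C$. So $D$ lies over a wider strip. The points of $D$ within $R_1$ of $B$ have height in $[e^{-R_1},1]$, and the claim follows. Since $K$ has infinite index, the claim also shows that $C\ne\HH$.

The space $C/K$ is obtained from $D/K$ by attaching $B/(K\cap P)$, for each $P\in\mathcal P(K)$, along a compact subset of $\partial B/(K\cap P)$. Let $\mu\in P$ represent the filling slope, and let $\Theta_P=T_j(P)/\rho_j(K\cap P)$. This is a solid torus with boundary $\partial B/\langle K\cap P,\mu\rangle$.

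If $K\cap P$ has rank two, then $K\cap P=P$, so $\partial\Theta_P=\partial B/(K\cap P)$. If $K\cap P=\langle z\rangle$, then $\partial\Theta_P$ is the quotient of the cylinder $\partial B/\langle z\rangle$ by $\mu$. This element translates along the cylinder by a fixed positive multiple of $|\mu\cdot z|$, which tends to infinity. So any given compact subset of the cylinder embeds in $\partial\Theta_P$ for large $j$.

For large $j$ we may therefore attach the solid tori $\Theta_P$ to $D/K$ in place of the sets $B/(K\cap P)$. Call the resulting compact length space $Z_j$. It maps naturally to $M_j$, since $D/K$ maps to a compact set on which the metric is unchanged. In the interior of a $\Theta_P$, this map is a local isometry of Riemannian manifolds. At every other point it is locally modelled on the inclusion of $C$, or of a horoball, in $\HH$. So it maps a neighbourhood of each point isometrically onto a convex set. By \cite[Proposition II.4.14]{BH} it is $\pi_1$-injective, and it lifts to an isometric embedding of the universal cover of $Z_j$ onto a closed convex set $C_j\subset Y_j$ containing $o$. A given frontier point of $C$ yields a frontier point of $C_j$ for large $j$, so $C_j\ne Y_j$.

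Let $C^\circ$ be $C$ with the interiors of the horoballs of $\mathcal B_K$ removed. It is a deformation retract of $C$, so $\pi_1(C^\circ/K)=K$. The natural map $C^\circ/K\to Z_j$ does not increase lengths. It is onto on $\pi_1$, because each map $\partial B/(K\cap P)\to\Theta_P$ is. Hence the image of $\pi_1(Z_j)$ in $G_j$ is $\rho_j(K)$, and $C_j/\rho_j(K)=Z_j$. Each point of $D/K$ can be joined to the base point in $C^\circ/K$ by a path of length at most some constant $R$. This gives the stated description of $C_j$.

Finally, a nonempty closed convex set invariant under the cocompact group $G_j$ contains every geodesic line, and so equals $Y_j$. Thus $\rho_j(K)\ne G_j$.
\end{proof}

For a nontrivial subgroup $H\le G_j$, let $\hull(H)\subset Y_j$ be the closed convex hull of the limit set of $H$ together with all points moved at most $100\delta$ by some nontrivial element of $H$.

\begin{lem}\label{near}
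Let $K,K'$ be admissible and let $\kappa>0$. There is a finite set $S\subset\Gamma$ with the following property for all large $j$. If $g\in G_j$ and
$$d\bigl(\hull(\rho_j(K)),\ g\hull(\rho_j(K'))\bigr)\le\kappa,$$
then $g\in\rho_j(KP\gamma P'K')$ for some $\gamma\in S$, where $P$ is trivial or in $\mathcal P(K)$, and $P'$ is trivial or in $\mathcal P(K')$.
\end{lem}

\begin{proof}
In this proof, ``bounded'' means bounded independently of $j$ and $g$. Let $C_j$ and $C_j'$ be given by Lemma \ref{convex} for $K$ and $K'$, with a common constant $R$.

Suppose a nontrivial $h\in\rho_j(K)$ moves a point $x\notin C_j$ by at most $100\delta$. Let $y$ be the projection of $x$ to $C_j$, so that $hy$ is the projection of $hx$. Since the curvature is at most $-1/2$, the distance $d(y,hy)$ tends to $0$ as $d(x,C_j)\to\infty$, uniformly in $j$. But $y$ is a frontier point of $C_j$, so it has depth at most $R$, and $d(y,hy)\ge\eta$ by (a). Hence $d(x,C_j)$ is bounded. Closed metric neighbourhoods of $C_j$ are convex and invariant, so $\hull(\rho_j(K))$ lies in a bounded neighbourhood of $C_j$. The same holds for $K'$.

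Thus there are points $x\in C_j$ and $x'\in gC_j'$ with $d(x,x')\le\kappa'$, for a constant $\kappa'$. Suppose $x$ has depth greater than $\kappa'+R$. Then $x$ and $x'$ lie in one tube $T$, both at depth greater than $R$. By Lemma \ref{convex}, $T$ is contained in both $C_j$ and $gC'_j$, and we replace $x$ and $x'$ by a single point of $\partial T$.

So we may assume that $x$ and $x'$ have bounded depth. By Lemma \ref{convex} and (b), $x$ is at bounded distance from $\rho_j(KP)o$, and $x'$ is at bounded distance from $g\rho_j(K'P')o$, with $P$ and $P'$ as in the statement. Now apply (a).
\end{proof}

We use the theorem of Kapovich and Weidmann \cite[Theorem 2.4]{KW1} in the following form. The hulls used there are contained in ours, so this is a weakening of their statement.

\begin{thm}\label{nielsen}
For each $r$ there is a constant $\kappa$, depending only on $r$ and $\delta$, with the following property. Suppose $G_j$ is generated by nontrivial subgroups $H_1,\dots,H_a$ and elements $t_1,\dots,t_b$, where $a+b\le r$. Then either $G_j=H_1*\dots*H_a*F_b$, with $F_b$ free on the $t_l$, or one can replace each $H_i$ by a conjugate and the $t_l$ by $b$ other elements, so that the new system generates $G_j$ and satisfies one of these conditions:
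\begin{itemize}
\item[(1)] $d(\hull(H_i),\hull(H_{i'}))\le\kappa$ for some $i\ne i'$;
\item[(2)] $d(\hull(H_i),t_l\hull(H_i))\le\kappa$ for some $i$ and $l$;
\item[(3)] $d(x,t_lx)\le\kappa$ for some $l$ and some $x\in Y_j$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{trade}]
A {\it state} consists of nontrivial, finitely generated, saturated subgroups $K_1,\dots,K_a$ of $\Gamma$ and an integer $b\ge0$, with $a+b\le r$, satisfying two conditions. First, for infinitely many $j$ the group $G_j$ is generated by conjugates $H_i=g_i\rho_j(K_i)g_i^{-1}$ and $b$ further elements $t_1,\dots,t_b$. The $g_i$ and the $t_l$ may depend on $j$. Second,
$$\sum_{i=1}^a b_1(K_i)+2a+4b\le4r. \eqno(3.1)$$
By hypothesis, $a=0$ and $b=r$ give a state. Choose a state with $a+2b$ least. If some $K_i$ is not admissible, then it has finite index or is geometrically infinite, and $b_1(K_i)\le4r-2$ by (3.1). The theorem then holds. So assume that all the $K_i$ are admissible. We will find a state with smaller $a+2b$.

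For large $j$, the group $G_j$ is freely indecomposable and not cyclic. So the free product alternative in Theorem \ref{nielsen} would force $a=1$, $b=0$ and $\rho_j(K_1)=G_j$, contrary to Lemma \ref{convex}. Hence we may assume that one of (1), (2), (3) holds, with the same indices, for infinitely many $j$. In each case below, the data $P,P',\gamma$ range over finite sets, and we pass to a subsequence on which they are constant. Note that adjoining to a group $K$ a subgroup $P$ with $K\cap P\ne1$ raises $b_1$ by at most one.

\medskip
Case (1). Lemma \ref{near} gives $g_i^{-1}g_{i'}\in\rho_j(K_iP\gamma P'K_{i'})$. So $H_i$ and $H_{i'}$ both lie in $g_i\rho_j(K)g_i^{-1}$, where
$$K=\langle K_i,\ P,\ \gamma K_{i'}\gamma^{-1},\ \gamma P'\gamma^{-1}\rangle .$$
Replace $K_i$ and $K_{i'}$ by the group $K^*$ of Lemma \ref{saturate}. Then $a$ drops by one, and $\sum b_1$ grows by at most $2$.

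\medskip
Case (2). Lemma \ref{near} gives $g_i^{-1}t_lg_i\in\rho_j(K_iP\gamma P'K_i)$. Replace $K_i$ by $\langle K_i,P,P',\gamma\rangle^*$, and delete $t_l$. Then $b$ drops by one, and $\sum b_1$ grows by at most $3$.

\medskip
Case (3). If $x$ has depth greater than $\kappa$, then $t_l$ preserves the tube containing $x$. So $t_l$ is conjugate into $\rho_j(P)$, where $P$ is one of finitely many representatives of the cusps. Otherwise, (b) and (a) show that $t_l$ is conjugate to $\rho_j(\gamma)$, with $\gamma$ in a finite set. Delete $t_l$ and add $P$, respectively $\langle\gamma\rangle$, to the list of subgroups, adding nothing if $\gamma=1$. Both groups are saturated. Then $b$ drops by one, $a$ grows by at most one, and $\sum b_1$ grows by at most $2$.

\medskip
In each case the new system still generates $G_j$ for infinitely many $j$. The number $a+b$ does not grow, (3.1) is preserved, and $a+2b$ drops. This contradicts the choice of the state.
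\end{proof}

\section{Proof of Theorem \ref{lower}}

It remains to bound from below the first Betti number of the subgroup found in Theorem \ref{trade}. We recall two facts.

\begin{lem}\label{facts}
(1) (Half lives, half dies; see \cite[Lemma 4.2]{LW}.) If $Z$ is a compact orientable 3-manifold, then the image of $H_1(\partial Z;\Q)$ in $H_1(Z;\Q)$ has dimension $\frac12\dim H_1(\partial Z;\Q)$.

(2) (Tameness \cite{Ag1,CG} and the covering theorem \cite{Ca}.) Let $X$ be a hyperbolic 3-manifold, and let $K\le\pi_1(X)$ be finitely generated and geometrically infinite. Then $K$ is a surface group, and a subgroup of index at most two in $K$ is the group of a fiber in a finite cover of $X$ which fibers over the circle.
\end{lem}

\begin{pro}\label{betti}
Let $X$ be a hyperbolic 3-manifold with $N\ge1$ cusps. If a finitely generated subgroup $K\le\pi_1(X)$ has finite index or is geometrically infinite, then $b_1(K)\ge N-1$.
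\end{pro}

\begin{proof}
If $K$ has finite index, the corresponding cover has at least $N$ boundary tori. So $b_1(K)\ge N$ by Lemma \ref{facts} (1).

If $K$ is geometrically infinite, consider the fibered cover in Lemma \ref{facts} (2). Its fiber meets every boundary torus. So $K$ is the group of a surface, possibly non-orientable, with at least one boundary circle over each cusp of $X$. A compact surface with at least $N$ boundary circles has $b_1\ge N-1$.
\end{proof}

Now suppose that $\rk(\pi_1(X(\mu_j)))\le r$ for infinitely many $j$. Theorem \ref{trade} and Proposition \ref{betti} give $N-1\le4r-2$, and so $r>N/4$. This proves Theorem \ref{lower}. \qed

\medskip
Applying it to the manifold and the generic sequence of Theorem \ref{examples}, with $j$ large, completes the proof of Theorem \ref{main}.

\end{document}
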